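\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title{A Phase Transition in Nonlinear Filtering\\ with Fractional Gaussian Noise}
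\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the nonlinear filter of a dissipative system driven by
fractional Brownian motion forgets its initial condition, and show that the
answer changes at Hurst parameter $H=1/2$. For $H\le1/2$ the filter is stable
in total variation, in every dimension, for non-convex drifts and at every
signal-to-noise ratio. For each $H>1/2$ stability fails already for a
finite-dimensional fractional Ornstein--Uhlenbeck process observed in white
noise. The signal forgets its starting point exponentially fast, yet two
filters fed the same observations remain almost mutually singular for all
time. For $H>3/4$, instability occurs however weak the observations are.
The proof of instability is a multiscale argument which establishes
long-range order under the conditional law.
\end{abstract}

\section{Introduction}

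In nonlinear filtering, a hidden signal $X$ is tracked through a noisy
observation process $Y$. If $\cY_t$ is the information carried by $Y$ on
$[0,t]$ and $\mu$ is the law of $X_0$, the object to be computed is the filter
\[
 \pi_t^\mu(\phi):=\E^\mu[\phi(X_t)\mid\cY_t].
\]
The prior $\mu$ is seldom known. The filter can therefore be trusted over long
horizons only if it is \emph{stable}: two filters started from different
priors, and fed the same observations, should merge as $t\to\infty$.

For Markov signals this question goes back to Kunita \cite{Kun}. Van Handel
\cite{vH09} proved that the filter is stable when the signal is ergodic in
total variation and the observation noise is nondegenerate. Tong and van Handel
\cite{TvH} extended this to infinite-dimensional signals which admit suitable
asymptotic couplings. Instability of a mixing signal under noisy observation
is known in two constructions of a quite different kind. Van Handel
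\cite{vH12} uses a random walk in random scenery, and Rebeschini and van Handel
\cite{RvH} find a phase transition in a lattice model with infinitely many
observed components.

Filtering with fractional noise was developed by Coutin and Decreusefond
\cite{CD} and by Kleptsyna, Le Breton and Roubaud \cite{KLR}, among others.
Cass, Crisan and Iannucci \cite{CCI}, whose work is our starting point, treat
Volterra Gaussian noises in both the Young and the rough regime. They study
robustness with respect to the observed path and regularity of the conditional
law, on a fixed time interval. For long times, Afterman, Chigansky, Kleptsyna
and Marushkevych \cite{ACKM} computed the limiting error of the linear filter,
and pointed out that the nonlinear long-time theory covers only Markov models.

We consider the system
\begin{equation}\label{eq:system}
 X_t=X_0+\int_0^tb(X_s)\,ds+B_t,\qquad
 Y_t=\lambda\int_0^th(X_s)\,ds+W_t,
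\end{equation}
where $B$ is a fractional Brownian motion in $\R^d$ with Hurst parameter $H$,
$W$ is an independent Brownian motion and $\lambda>0$ measures the strength of
the observations. Hairer \cite{Hai} showed that for dissipative $b$ the signal
is ergodic whatever the value of $H$. The Markovian theory then suggests that
the filter is always stable. We prove that \emph{this is true if and only if
$H\le1/2$}. More precisely:
\begin{itemize}
\item For $H\le1/2$ the filter is stable for every dissipative drift, every
sensor $h$ and every $\lambda$, under mild regularity assumptions
(Theorem~\ref{thm:stable}).
\item For $H>1/2$, take $b(x)=-x$, a dimension $d\ge d_0(H)$ and any continuous
sensor which determines $x$ up to sign. If $\lambda$ is large, the filters
started at $x$ and at $-x$ stay almost singular for all time
(Theorem~\ref{thm:unstable}).
\item For $H>3/4$, large $d$ and the quadratic sensor, the filter is unstable
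for every $\lambda>0$ (Theorem~\ref{thm:weak}).
\end{itemize}
To our knowledge, this is the first example of a mixing, finite-dimensional
stochastic differential equation whose filter is unstable under white
observation noise.

The threshold has a simple heuristic explanation. The past of $B$ acts on its
future as a drift of size $t^{H-1}$. For $H<1/2$ this drift is square
integrable, so that it can be hidden in the observation noise. For $H>1/2$ it
cannot. Reversing the sign of the signal after some time then contradicts the
observations on every scale, and over a horizon $L$ this costs an energy of
order $d\log L$, against an entropy of $\log L$. This is the balance which
orders the one-dimensional Ising and percolation models with $1/r^2$
interaction \cite{FS,NS}.

The paper is organised as follows. Section~2 collects the Gaussian tools, and
Section~3 gives the assumptions and the three theorems.

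Section~4 proves stability. That square-integrable couplings lead to filter
stability is an idea of Tong and van Handel \cite{TvH}, and for strictly
contracting drifts our result is close to theirs. The new ingredient is a
control which removes the effect of the remote past without any contraction.
We combine it with a direct martingale argument.

Sections~5 and~6 are the core of the paper. In Section~5 we show that the
average of the signal over a block of any length can be recovered from the
observations, up to a sign attached to that block. In Section~6 we show that
these signs can be synchronised over arbitrary distances. Multiscale schemes
for recovering signs from independent noisy comparisons appear in
\cite{AMMSS}, and long-range order for Bayesian posteriors is also the subject
of \cite{GS}. In our problem no comparisons are observed, and all the errors
are long-range dependent.

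Section~7 deduces the two instability theorems. The appendix proves two
estimates for the fractional Ornstein--Uhlenbeck process.

\section{Preliminaries}

We write $\|\cdot\|_2$ for the norm of $L^2(\P)$, and normalise the total
variation distance to take values in $[0,1]$.

\subsection{Fractional Brownian motion as a Volterra process}

We use the representation of Mandelbrot and Van Ness \cite{MVN},
\[
 B_t=c_H\int_\R\big((t-u)_+^{H-1/2}-(-u)_+^{H-1/2}\big)\,dV_u ,
\]
where $V$ is a two-sided Brownian motion in $\R^d$. For $s,t\ge0$ it gives
\begin{equation}\label{eq:split}
 B_{s+t}-B_s=M^s_t+\tilde B^s_t,\qquad
 \tilde B^s_t:=c_H\int_0^t(t-u)^{H-1/2}\,dV_{s+u}.
\end{equation}
The continuous path $M^s$ is determined by $V$ up to time $s$, and its law does
not depend on $s$. It vanishes if $H=1/2$. In general it is smooth on
$(0,\infty)$, with $\|\dot M^s_t\|_2=Ct^{H-1}$ and
$\|\ddot M^s_t\|_2=C't^{H-2}$. We put $\tilde B:=\tilde B^0$.

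Let $H\le1/2$, and let $v$ be locally Lipschitz with $v_0=0$. Then
\begin{equation}\label{eq:CM}
 v_t=c_H\int_0^t(t-u)^{H-1/2}g_u\,du,\qquad
 \int_0^\infty|g|^2\le C\int_0^\infty\big(|v|^2+|\dot v|^2\big),
\end{equation}
where $g$ is a multiple of the Riemann--Liouville integral
$I_{0+}^{1/2-H}\dot v$. In particular $g$ is adapted if $v$ is. The inequality
follows from Plancherel's theorem and $|\omega|^{H+1/2}\le1+|\omega|$.

\subsection{Gaussian inequalities}

Let $\cH_1,\dots,\cH_m$ be closed subspaces of a Gaussian Hilbert space. Denote
by $\cor(\cH_i,\cH_j)$ the supremum of the correlations between their elements.
We use three known facts.
\begin{enumerate}
\item[(G1)] If $p\ge1+\max_i\sum_{j\ne i}\cor(\cH_i,\cH_j)$ and
$A_i\in\sigma(\cH_i)$, then $\P(\bigcap_iA_i)\le\prod_i\P(A_i)^{1/p}$.
Indeed, $\E(\sum\xi_i)^2\le p\sum\E\xi_i^2$ for $\xi_i\in\cH_i$, which is the
hypothesis of Theorem~1(i) in \cite{CDP}. That theorem is finite-dimensional,
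and the general case follows by martingale convergence.
\item[(G2)] If $F_i\in L^2(\sigma(\cH_i))$ is centred and has first chaos
component $\xi_i$, then
\[
 |\E F_1F_2|\le|\E\xi_1\xi_2|+\cor(\cH_1,\cH_2)^2\|F_1\|_2\|F_2\|_2 .
\]
This holds because conditional expectation acts on the $n$-th chaos as the
$n$-th tensor power of the orthogonal projection \cite[Chapter~4]{Jan}.
\item[(G3)] If $\xi$ is a centred Gaussian vector whose covariance has norm at
most $\Gamma$, and $A$ is symmetric, then by the Hanson--Wright inequality
\cite{RV}
\[
 \P\big(|\xi^\top A\xi-\E\xi^\top A\xi|>u\big)
 \le2\exp\Big(-c\min\Big\{\frac{u^2}{\Gamma^2\|A\|_{\HS}^2},
 \frac u{\Gamma\|A\|}\Big\}\Big).
\]
\end{enumerate}

\subsection{The fractional Ornstein--Uhlenbeck process}

Let $H>1/2$ and $Z_t:=\int_{-\infty}^te^{-(t-s)}\,dB_s$. The coordinates of $Z$
are independent stationary Gaussian processes. Their spectral density is
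$c|\omega|^{1-2H}/(1+\omega^2)$, and their covariance $r$ is a positive multiple
of $e^{-|\cdot|}*|\cdot|^{2H-2}$; see \cite{CKM}. Hence
\begin{equation}\label{eq:r}
 c(1+|t|)^{2H-2}\le r(t)\le C(1+|t|)^{2H-2}.
\end{equation}
For an interval $I$, let $\cH(I)$ be the closed span of the coordinates of
$Z_t$ and $W_t-W_s$, for $s,t\in I$. The next two lemmas are proved in
Appendix~\ref{app}. Their constants depend only on $H$.

\begin{lemma}\label{lem:decor}
Let $I$ and $J$ be bounded intervals of length at least one.
\begin{enumerate}
\item[(i)] There is a linear map $\Lambda_I:\cH(I)\to\R^d$ with
$|\Lambda_I\xi|\le C\|\xi\|_2$, which vanishes on the increments of $W$ and
sends $Z^a_t$ to $|I|^{H-1}$ times the $a$-th basis vector, for all $t\in I$.
\item[(ii)] Suppose that $\Delta:=\operatorname{dist}(I,J)\ge
\max\{1,|I|/2,|J|/2\}$. For $\xi\in\cH(I)$ and $\xi'\in\cH(J)$,
\[
 |\E\xi\xi'|\le C\big(|I||J|/\Delta^2\big)^{1-H}\|\xi\|_2\|\xi'\|_2 .
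\]
If $\Lambda_I\xi=0$, the right-hand side may be multiplied by $|I|/\Delta$.
\end{enumerate}
\end{lemma}

When $b(x)=-x$, the signal in \eqref{eq:system} is
$X_t=Z_t+e^{-t}(X_0-Z_0)$, with $X_0$ independent of $Z$.

\begin{lemma}\label{lem:TV}
For $T\ge1$, the total variation distance between the laws of
$X|_{[T,\infty)}$ and $Z|_{[T,\infty)}$ is at most
$\E[1\wedge Ce^{-T}|X_0-Z_0|]$.
\end{lemma}

\section{Setup and stability of the signal--observation system}

Let $b:\R^d\to\R^d$ be Lipschitz and $h:\R^d\to\R^{d_Y}$ continuous. Under
$\P^\mu$, the pair $(X,Y)$ solves \eqref{eq:system}, where $X_0$, $V$ and $W$
are independent and $X_0$ has law $\mu$. We write $\P^x$ and $\pi^x$ when
$\mu=\delta_x$, and set $\cY_t:=\sigma(Y_s:s\le t)$. For every prior, the law of
$Y|_{[0,t]}$ is equivalent to Wiener measure. Thus $\pi^\nu_t$ is defined
$\P^\mu$-almost surely, for all $\mu$ and $\nu$.

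\begin{remark}
In \cite{CCI} the observation has Volterra noise and Volterra drift. In our
notation it is the process $\int_0^tK(t,s)\,dY_s$, and the kernel $K$ is assumed
to be such that this process generates the same filtration as $Y$. The filter
is then the same, so our results hold for that observation model too. Only the
Hurst parameter of the \emph{signal} matters.
\end{remark}

\begin{definition}
The filter is \emph{stable} if $\E^\mu\|\pi^\mu_t-\pi^\nu_t\|_{\TV}\to0$ as
$t\to\infty$, for all priors $\mu$ and $\nu$.
\end{definition}

Our first condition contains the dissipativity assumption of \cite{Hai}. It
allows the signal to have any finite number of potential wells.

\begin{condition}\label{cond:diss}
The drift $b$ is $C^2$, with bounded first and second derivatives. There are
positive constants $c_b,C_b,C_h,n_h$ such that, for all $x,y\in\R^d$,
\[
 \langle b(x)-b(y),x-y\rangle\le C_b-c_b|x-y|^2,\qquad
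 |h(x)-h(y)|\le C_h(1+|x|+|y|)^{n_h}|x-y| .
\]
\end{condition}

\begin{theorem}\label{thm:stable}
Suppose that $H\le1/2$ and that Condition~\ref{cond:diss} holds. Then the
filter is stable for every $\lambda>0$.
\end{theorem}

The second condition describes a sensor which loses only the sign of the
signal.

\begin{condition}\label{cond:sign}
The drift is $b(x)=-x$. The sensor $h$ is continuous, and $h(x)=h(y)$ if and
only if $x=\pm y$.
\end{condition}

The sensors $xx^\top$ and $xx^\top/(1+|x|^2)$, together with $b(x)=-x$, satisfy
both conditions. Under Condition~\ref{cond:sign}, reflecting the prior through
the origin reflects the filter. Put $\varphi(x):=x/|x|$ and $\varphi(0):=0$.
Then $\pi_t^\nu(\varphi)=0$ for every symmetric prior $\nu$, and
$\pi_t^{-x}(\varphi)=-\pi_t^x(\varphi)$.

\begin{theorem}\label{thm:unstable}
For every $H>1/2$ there exists $d_0(H)$ with the following property. If
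$d\ge d_0(H)$, Condition~\ref{cond:sign} holds and $\mu(\{0\})=0$, then
\[
 \liminf_{\lambda\to\infty}\ \inf_{t\ge0}\ \E^\mu|\pi^\mu_t(\varphi)|^2
 \ge|\mu(\varphi)|^2 .
\]
In particular, for every $x\ne0$,
\[
 \lim_{\lambda\to\infty}\ \inf_{t\ge0}\
 \E^x\|\pi^x_t-\pi^{-x}_t\|_{\TV}=1 .
\]
\end{theorem}

The second assertion follows from the first, since
$\|\pi^x_t-\pi^{-x}_t\|_{\TV}\ge|\pi_t^x(\varphi)|$. The first also gives
instability for equivalent priors, such as $\mathcal N(x,\Id)$ and
$\mathcal N(0,\Id)$.

\begin{corollary}
Fix $H\in(0,1)$. The filter is stable for all systems satisfying
Condition~\ref{cond:diss} if and only if $H\le1/2$.
\end{corollary}

Beyond $H=3/4$, the usual threshold for quadratic functionals of long-memory
processes \cite{Taq}, the observations need not be strong.

\begin{theorem}\label{thm:weak}
For every $H>3/4$ there exists $d_0'(H)$ with the following property. If
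$d\ge d_0'(H)$, $b(x)=-x$ and $h(x)=xx^\top$, then for every $\lambda>0$ there
is $x\in\R^d$ such that
\[
 \limsup_{t\to\infty}\E^x\|\pi^x_t-\pi^{-x}_t\|_{\TV}>0 .
\]
\end{theorem}

\begin{remark}
We do not optimise the dimension, and we do not treat the multiplicative noise
allowed in \cite{CCI}. For $1/2<H<3/4$ we expect the filter in
Theorem~\ref{thm:unstable} to be stable for bounded $h$ and small $\lambda$,
but we do not prove this.
\end{remark}

\section{Stability of the filter for \texorpdfstring{$H\le1/2$}{H at most 1/2}}

Throughout this section the hypotheses of Theorem~\ref{thm:stable} are in
force. Let $\cF_s$ be generated by $X_0$ and by $V$ and $W$ up to time $s$. By
\eqref{eq:split}, the past affects the future only through the \emph{state}
$\xi_s:=(X_s,M^s)$. The plan is to show that any two typical states give
equivalent laws to the future observations, even when these are supplemented
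by exact values of the signal at a discrete set of times.

For a deterministic state $\xi=(x,M)$, define
\[
 X^\xi_t=x+\int_0^tb(X^\xi_s)\,ds+M_t+\tilde B_t,\qquad
 Y^\xi_t=\lambda\int_0^th(X^\xi_s)\,ds+W_t .
\]
Call $\mathbb T\subset[1,\infty)$ \emph{sparse} if its points are at mutual
distance at least $2$. Let $Q^{\mathbb T}_\xi$ be the law of
$(Y^\xi,X^\xi|_{\mathbb T})$. Fix $\beta\in(1/2,1-H)$ if $H<1/2$, and
$\beta=3/4$ if $H=1/2$. Let $\cK_R$ be the set of states such that $M$ is
continuous, $M_0=0$, $M$ is $C^1$ on $[1/2,\infty)$, and
\[
 |x|\le R,\qquad\sup_{[0,1]}|M|\le R,\qquad
 |\dot M_t|\le Rt^{-\beta}\quad(t\ge1/2).
\]

Suppose that $X_t=X_k+\int_k^tb(X_s)\,ds+n_t$ on $[k,k+1]$. Differentiating
$|X_t-n_t|^2$ and using Condition~\ref{cond:diss} gives
\begin{equation}\label{eq:diss}
 |X_t|\le e^{-c(t-k)}|X_k|+C\Big(1+\sup_{[k,k+1]}|n|\Big).
\end{equation}
By iteration, $(X_s)_{s\ge0}$ is tight under every $\P^\mu$. Moreover,
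$\sup_{t\ge1/2}t^\beta|\dot M^s_t|$ is at most
$\int_{1/2}^\infty t^\beta|\ddot M^s_t|\,dt$, which has finite mean. Hence
\begin{equation}\label{eq:tight}
 \lim_{R\to\infty}\ \inf_{s\ge0}\ \P^\mu(\xi_s\in\cK_R)=1 .
\end{equation}

Our control will act only where $Db$ is invertible. The next lemma shows that
such points are visited often.

\begin{lemma}\label{lem:hit}
There exist $C_1<\infty$, $\tau\in(0,1/2)$ and $p>0$ such that the set
\[
 \mathcal G:=\{y:Db(y)\text{ is invertible and }\|Db(y)^{-1}\|\le C_1\}
\]
satisfies $\P(X^\xi_{k+\tau}\in\mathcal G\mid\cF_k)\ge p$, for all states $\xi$
and all integers $k\ge0$.
\end{lemma}

\begin{proof}
Choose $R_0$ with $c_bR_0^2>C_b+R_0$. For $x\in\R^d$ and $|z|\le1$, the vector
field $y\mapsto b(y)-b(x)-z$ points inwards on the sphere $|y-x|=R_0$. By
Brouwer's theorem it has a zero inside. The image under $b$ of any ball of
radius $R_0$ therefore contains a unit ball. By the area formula, every ball of
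radius $R_0$ contains a point at which $|\det Db|\ge R_0^{-d}$. Since $Db$ is
bounded and Lipschitz, there are $C_1$ and $r_0\le1$ such that $\mathcal G$
contains a ball of radius $r_0$ centred within distance $R_0$ of any given
point.

Choose $\tau<1/2$ with $(e^{\tau\|Db\|_\infty}-1)(R_0+1)<r_0/2$. After time $k$,
the noise is the sum of an $\cF_k$-measurable path and of $\tilde B^k$. Let $y$
be the solution started from $X_k^\xi$ with $\tilde B^k$ removed. It is
$\cF_k$-measurable. Take $|z|\le R_0$ such that $\mathcal G$ contains the ball
of radius $r_0$ about $y_{k+\tau}+z$. By Gronwall's inequality,
$X^\xi_{k+\tau}$ lies in this ball as soon as
$\sup_{t\le\tau}|\tilde B^k_t-tz/\tau|\le r_0/2$. By \eqref{eq:CM} and the
Cameron--Martin theorem, the conditional probability of this event is bounded
below uniformly in $|z|\le R_0$.
\end{proof}

\begin{proposition}\label{prop:ac}
For all $R,\eps>0$ there exists $C$ such that
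\[
 Q^{\mathbb T}_\xi(A)\le\eps+C\,Q^{\mathbb T}_{\xi'}(A)^{1/2}
\]
for all $\xi,\xi'\in\cK_R$, all sparse $\mathbb T$ and all measurable $A$.
\end{proposition}

\begin{proof}
Write $\xi=(x,M)$, $\xi'=(x',M')$ and $X=X^\xi$. Put $\alpha=H/2$, and choose
$\delta>0$ so small that $\zeta:=\delta/\alpha$ satisfies
\begin{equation}\label{eq:delta}
 (n_h+1)\delta+2\zeta<\beta-1/2 .
\end{equation}
All constants below are deterministic and independent of $\xi$, $\xi'$ and
$\mathbb T$.

\emph{Step 1: a good event.} Call an integer $k\ge1$ \emph{active} if
$X_{k+\tau}\in\mathcal G$ and $(k,k+1)\cap\mathbb T=\emptyset$. Let $\Omega_0$
be the event that, for every $k\ge1$,
\[
 \sup_{[0,k+1]}|X|+[X]_{\alpha;[k,k+1]}\le C_2k^\delta
 \quad\text{and}\quad(k,k+C_2k^\delta]\text{ contains an active integer.}
\]
Here $[\,\cdot\,]_\alpha$ is the H\"older seminorm. The seminorms
$[\tilde B]_{\alpha;[k,k+1]}$ have moments of all orders, bounded uniformly in
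$k$. Of two consecutive integers, at least one satisfies
$(k,k+1)\cap\mathbb T=\emptyset$. Thus \eqref{eq:diss}, Lemma~\ref{lem:hit} and
a union bound give $\P(\Omega_0)\ge1-\eps$ for $C_2$ large.

\emph{Step 2: the control.} Given an adapted path $\rho$, define
\[
 \eta_t:=x'-x+M'_t-M_t+\int_0^t\big(b(X_s+\rho_s)-b(X_s)\big)\,ds,\qquad
 v:=\rho-\eta .
\]
Then $X+\rho$ solves the equation for $X^{\xi'}$, with $\tilde B+v$ in place of
$\tilde B$. We choose $\rho$ so that it vanishes on $\mathbb T$ and so that $v$
has finite energy.

On $[0,1]$, take $\rho_t=\min\{1,2-2t\}(x'-x+M'_t-M_t)$. Then $v_0=0$, and $v$
is Lipschitz on $[0,1]$ with a deterministic constant. After time $1$, set
$\rho=0$ except on the intervals $[k+\tau,k+\tau+\tau_k]$ with $k$ active. Here
$\tau_k:=c_1k^{-\zeta}$, and $c_1<1/2$ will be small. On such an interval, put
\[
 \rho_t:=-\frac1{\tau_k}\,\chi\Big(\frac{t-k-\tau}{\tau_k}\Big)\,
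 Db(X_{k+\tau})^{-1}\hat\eta_k .
\]
In this formula $\chi$ is the tent function on $[0,1]$ with integral one, and
$\hat\eta_k$ is the projection of $\eta_{k+\tau}$ onto the centred ball of
radius $c_1\tau_k$. The path $\rho$ is adapted and vanishes on $\mathbb T$.

On such an interval $|\rho_t|\le2C_1c_1$, and on $\Omega_0$ we also have
$|X_t-X_{k+\tau}|\le C_2c_1^\alpha$. By Taylor's formula, if $c_1$ is small,
\[
 \Big|\int_{k+\tau}^{k+\tau+\tau_k}\big(b(X+\rho)-b(X)\big)\,ds+\hat\eta_k\Big|
 \le\|D^2b\|_\infty(C_2c_1^\alpha+2C_1c_1)\,C_1|\hat\eta_k|
 \le\tfrac12|\hat\eta_k| .
\]

\emph{Step 3: decay of $\eta$ on $\Omega_0$.} List the active integers as
$k_1<k_2<\cdots$, and put $u_j:=|\eta_{k_j+\tau}|$ and $a_j:=c_1\tau_{k_j}$.
Then $u_1\le C$, and the last estimate gives
\[
 u_{j+1}\le u_j-\tfrac12\min\{u_j,a_j\}+f_j,\qquad
 f_j:=2RC_2k_j^{\delta-\beta}.
\]
We have $j\le k_j\le Cj^{1/(1-\delta)}$ and $k_{j+1}/k_j\le1+C_2j^{\delta-1}$.
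By \eqref{eq:delta}, the series $\sum a_j$ diverges at a deterministic rate, and
beyond a deterministic index
\[
 8f_j\le a_j,\qquad a_{j+1}\ge\tfrac34a_j,\qquad f_{j+1}\ge\tfrac34f_j .
\]
For such $j$, if $u_j>a_j$ then $u_{j+1}\le u_j-\frac38a_j$. If $u_j\le a_j$
then $u_{j+1}\le\frac12u_j+f_j\le a_{j+1}$. The second alternative thus holds
from a deterministic index onwards. From then on,
$u_{j+1}/f_{j+1}\le\frac23u_j/f_j+\frac43$, so that $u_j\le Cf_j$ for all $j$.
It follows that, for $t\ge1$,
\[
 |\eta_t|\le Ct^{\delta-\beta},\qquad
 |\rho_t|+|\dot\eta_t|\le Ct^{\zeta+\delta-\beta},\qquad
 |\dot\rho_t|\le Ct^{2\zeta+\delta-\beta}.
\]
Let $g$ be associated with $v$ by \eqref{eq:CM}, and let
$g':=\lambda(h(X)-h(X+\rho))$. Then $|g'_t|\le Ct^{n_h\delta}|\rho_t|$ for
$t\ge1$. By \eqref{eq:delta}, we obtain $\int_0^\infty(|g|^2+|g'|^2)<C_3$ on
$\Omega_0$.

\emph{Step 4: change of measure.} Set $g$ and $g'$ to zero once their joint
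energy reaches $C_3$. This changes nothing on $\Omega_0$. By Girsanov's theorem,
$(V+\int g,W+\int g')$ is a Brownian motion on $[0,\infty)$ under an equivalent
measure $\bar\P$, and $\bar\E[(d\P/d\bar\P)^2]\le e^{C_3}$. Let $O'$ be the pair
$(Y^{\xi'},X^{\xi'}|_{\mathbb T})$ constructed from this shifted noise. Its law
under $\bar\P$ is $Q^{\mathbb T}_{\xi'}$, and on $\Omega_0$ it equals
$(Y^\xi,X^\xi|_{\mathbb T})$. By the Cauchy--Schwarz inequality,
\[
 Q^{\mathbb T}_\xi(A)\le\eps+\P(O'\in A)
 \le\eps+e^{C_3/2}Q^{\mathbb T}_{\xi'}(A)^{1/2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
It suffices to prove convergence along sequences $t_n\to\infty$ with
$t_{n+1}-t_n\ge2$. Let $\bar\mu=(\mu+\nu)/2$ and work under $\P^{\bar\mu}$. Put
\[
 \mathcal T_n:=\cY_\infty\vee\sigma(X_{t_m}:m\ge n).
\]
We claim that $\bigcap_n\mathcal T_n=\cY_\infty$ up to null sets.

Let $A\in\bigcap_n\mathcal T_n$. For each $s$, the event $A$ is determined by
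$Y|_{[0,s]}$, by the later increments of $Y$, and by the values $X_{t_m}$ with
$t_m\ge s+1$. Hence
\[
 p_s:=\P(A\mid\cF_s)=Q^{\mathbb T_s}_{\xi_s}(A_s),
\]
where $\mathbb T_s$ is sparse and the set $A_s$ depends only on $Y|_{[0,s]}$.
Let $\xi'_s$ be a copy of $\xi_s$, conditionally independent given $\cY_s$, and
let $p'_s:=Q^{\mathbb T_s}_{\xi'_s}(A_s)$. By martingale convergence
$p_s\to\mathbf 1_A$. Since $p'_s$ has the same law as $p_s$, both approach the
set $\{0,1\}$ in probability. When $\xi_s,\xi'_s\in\cK_R$,
Proposition~\ref{prop:ac} gives $p_s\le\frac12+C\sqrt{p'_s}$, and the same with
the roles exchanged. So one of them cannot be near $0$ while the other is near
$1$. By \eqref{eq:tight}, $p_s-p'_s\to0$ in probability, and therefore
\[
 \E\big|p_s-\P(A\mid\cY_s)\big|\le\E|p_s-p'_s|\to0 .
\]
Thus $\mathbf 1_A=\P(A\mid\cY_\infty)$, which proves the claim.

Let $f=(d\mu/d\bar\mu)(X_0)$. By Bayes' formula and Jensen's inequality,
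\[
 2\,\E^\mu\|\pi^\mu_{t_n}-\pi^{\bar\mu}_{t_n}\|_{\TV}
 =\E\big|\E[f\mid\cY_{t_n}\vee\sigma(X_{t_n})]-\E[f\mid\cY_{t_n}]\big|
 \le\E\big|\E[f\mid\mathcal T_n]-\E[f\mid\cY_{t_n}]\big| .
\]
The last two conditional expectations both converge to $\E[f\mid\cY_\infty]$,
so the left-hand side tends to zero. In the same way,
$\|\pi^\nu_{t_n}-\pi^{\bar\mu}_{t_n}\|_{\TV}\to0$ in $\P^\nu$-probability.
Finally, Proposition~\ref{prop:ac} shows that the laws $Q^\emptyset_\xi$, for
$\xi\in\bigcup_R\cK_R$, are all equivalent. Hence $\P^\mu$ and $\P^\nu$ are
equivalent on $\cY_\infty$, and the triangle inequality concludes the proof.
\end{proof}

\section{Reconstruction of the signal up to local signs}

We turn to $H>1/2$. In this section and the next, the signal is the stationary
process $Z$, the sensor $h$ is even and continuous, and
$Y=\lambda\int h(Z)+W$. Constants depend only on $H$ unless indicated
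otherwise.

Fix an integer $N\ge6$. A \emph{cell of level} $k\ge0$ is an interval
$(iN^k,(i+1)N^k]$ with $i\in\mathbb Z$. Its \emph{children} are the $N$ cells of
level $k-1$ inside it. For cells $I$ and $J$, put
\[
 G_I:=|I|^{-H}\int_IZ_t\,dt,\qquad\gamma(I,J):=\E[G^1_IG^1_J].
\]
If $|J|\le|I|$, then \eqref{eq:r} gives
\begin{equation}\label{eq:gamma}
 c\,(|I||J|)^{1-H}\operatorname{diam}(I\cup J)^{2H-2}\le\gamma(I,J)
 \le C(|J|/|I|)^{1-H}.
\end{equation}
Nearby block averages are thus positively correlated on every scale. In high
dimension this can be read off from a single sample.

For $\kappa\in(0,1]$, call the pair $(I,J)$ \emph{$\kappa$-typical} if
$|\langle G_I,G_J\rangle-d\gamma(I,J)|\le\kappa d$, and if the same holds for
$(I,I)$ and $(J,J)$. By (G3), this fails with probability at most
$6e^{-c\kappa^2d}$. There is a constant $C_0\ge1+\sup_I\gamma(I,I)$ such that,
whenever $(I,J)$ is $\kappa$-typical and
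$|u-G_I|,|v-G_J|\le2\kappa\sqrt d$,
\begin{equation}\label{eq:typ}
 |u|\le C_0\sqrt d,\qquad|\langle u,v\rangle-d\gamma(I,J)|\le C_0\kappa d .
\end{equation}
By Lemma~\ref{lem:decor}, we may also fix an integer $D\ge2$ such that
$\cor(\cH(I),\cH(J))\le1/2$ for cells of the same level whose indices differ by
at least $D$. For such cells, (G1) gives
\begin{equation}\label{eq:two}
 \P(A\cap A')\le\big(\P(A)\P(A')\big)^{2/3},\qquad
 A\in\sigma(\cH(I)),\quad A'\in\sigma(\cH(J)).
\end{equation}

An \emph{estimator} for $I$ is an $\R^d$-valued Borel function $\hat F$ of the
increments of $Y$ on $I$. Its error is measured up to sign:
\[
 \err(\hat F):=\min_\pm|\pm\hat F-G_I| .
\]
Let $\epsilon_k$ be the infimum of $\|\err(\hat F)\|_2$ over estimators for a
cell of level $k$. By stationarity it does not depend on the cell.

\subsection{The renormalisation step}

\begin{proposition}\label{prop:renorm}
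There exist $\eta_0>0$ and $N_0$, depending only on $H$, such that the
following holds. If $N\ge N_0$ and $d\ge d_1(H,N)$, then $\epsilon_k<\eta_0$
implies $\epsilon_{k+1}<\eta_0$, for every $k$, $h$ and $\lambda$.
\end{proposition}

\begin{proof}
\emph{Step 1: removing the linear part of the error.} Let $J$ be a cell of
level $k$, and let $\hat F$ be an estimator with $\|\err(\hat F)\|_2<\eta_0$.
Let $\theta$ be the sign of $\langle\hat F,G_J\rangle$, or of $G_J^1$ if that
inner product vanishes. Put $F=\theta\hat F$ and $e=F-G_J$, so that
$\|e\|_2<\eta_0$. The map $(Z,W)\mapsto(-Z,W)$ preserves the law and fixes $Y$,
while it reverses $e$. Hence $e$ is centred.

For a random vector $F'\in L^2(\sigma(\cH(J)))$, let $\Lambda(F')$ be the
$d\times d$ matrix whose $a$-th row is the image under $\Lambda_J$ of the first
chaos component of the $a$-th coordinate of $F'$. Then $\Lambda(G_J)=\Id$ and
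$\|\Lambda(e)\|_{\HS}\le C\eta_0$. Fix $\eta_0\le1$ with $C\eta_0\le1/2$. The
deterministic matrix $A=\Id+\Lambda(e)$ is invertible, and we replace $\hat F$
and $F$ by $A^{-1}\hat F$ and $A^{-1}F$. The new error is
$A^{-1}(e-\Lambda(e)G_J)$. It is centred, it is annihilated by $\Lambda$, and
its norm is at most $C\eta_0$.

Now let $I$ be a cell of level $k+1$, with children $I_1,\dots,I_N$. We have
obtained estimators $\hat F_i$ and signs $\theta_i$, measurable with respect to
$\sigma(\cH(I_i))$, such that
\[
 F_i:=\theta_i\hat F_i=G_{I_i}+e_i,\qquad
 \E e_i=0,\qquad\Lambda(e_i)=0,\qquad\|e_i\|_2\le C\eta_0 .
\]
For $n=|i-j|\ge2$, Lemma~\ref{lem:decor} and (G2) give
$|\E\langle e_i,e_j\rangle|\le C\eta_0^2(n^{2H-3}+n^{4H-4})$. Therefore
\begin{equation}\label{eq:contract}
 \Big\|N^{-H}\sum_ie_i\Big\|_2^2
 \le C\eta_0^2N^{1-2H}\sum_{n=1}^N(n^{2H-3}+n^{4H-4})=o(1)\,\eta_0^2
 \qquad(N\to\infty),
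\end{equation}
because $1/2<H<1$. Since $G_I=N^{-H}\sum_iG_{I_i}$, we would be done if the
signs $\theta_i$ were known.

\emph{Step 2: decoding the signs.} A \emph{solution} consists of signs
$\varsigma_1,\dots,\varsigma_N$ and a possibly empty set $S$ of at most $D$
consecutive indices, such that
\[
 |\hat F_i|\le C_0\sqrt d\quad\text{and}\quad
 \varsigma_i\varsigma_j\langle\hat F_i,\hat F_j\rangle>0
 \qquad\text{for all }i,j\notin S\text{ with }0<|i-j|\le2D+1 .
\]
If solutions exist, take the first one, in some fixed order, among those with
$|S|$ minimal, and set $\hat F_I:=N^{-H}\sum_{i\notin S}\varsigma_i\hat F_i$.
Otherwise set $\hat F_I:=0$. This is an estimator for $I$. For $N>2D+1$ it
always satisfies $|\hat F_I|\le C_0N^{1-H}\sqrt d$.

By \eqref{eq:gamma}, there is $\kappa_1\in(0,1]$, depending only on $H$, with
$C_0\kappa_1<\gamma(I_i,I_j)$ for $|i-j|\le2D+1$. Call $i$ \emph{bad} if
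$|e_i|>\kappa_1\sqrt d$. Let $E$ be the event that some pair of children is not
$\kappa_1$-typical, or that two bad indices differ by at least $D$.

Outside $E$, let $S_*$ be the smallest set of consecutive indices containing
the bad ones. Then $|S_*|\le D$, and $(\theta,S_*)$ is a solution by
\eqref{eq:typ}. The set $S\cup S_*$ has at most $2D$ elements, so its complement
is connected by steps of length at most $2D+1$. On this complement we must
therefore have $\varsigma_i=\varsigma\theta_i$ for a single sign $\varsigma$.
If no index is bad, then $S=S_*=\emptyset$ and
$\varsigma\hat F_I=N^{-H}\sum_iF_i$. If some index is bad, then
\[
 \Big|\varsigma\hat F_I-N^{-H}\sum_iF_i\Big|
 \le N^{-H}\Big(3DC_0\sqrt d+D\max_i|e_i|\Big)\le CN^{-H}\max_i|e_i| .
\]
In both cases, outside $E$,
\[
 \err(\hat F_I)\le N^{-H}\Big|\sum_ie_i\Big|+CN^{-H}\max_i|e_i| .
\]
The last term has $L^2$ norm at most $CN^{1/2-H}\eta_0$. Together with
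\eqref{eq:contract}, this allows us to fix $N_0$ such that
$\|\err(\hat F_I)\mathbf 1_{E^c}\|_2\le\eta_0/2$ for $N\ge N_0$.

\emph{Step 3: the exceptional event.} By Chebyshev's inequality, each index is
bad with probability at most $C/d$. By \eqref{eq:two},
\[
 \P(E)\le6N^2e^{-c\kappa_1^2d}+N^2(C/d)^{4/3}.
\]
Using $\err(\hat F_I)\le|\hat F_I|+|G_I|$, we obtain
\[
 \E\big[\err(\hat F_I)^2\mathbf 1_E\big]
 \le CN^2d\,\P(E)+2\,\E\big[|G_I|^2;\,|G_I|>C_0\sqrt d\,\big].
\]
For fixed $N$, the right-hand side tends to zero as $d\to\infty$, uniformly in
$k$, $h$ and $\lambda$. It is thus smaller than $\eta_0^2/4$ for $d$ large.
\end{proof}

\subsection{A spectral estimator for \texorpdfstring{$H>3/4$}{H>3/4}}

Proposition~\ref{prop:renorm} needs an accurate estimator to start from. When
$H>3/4$ and the sensor is quadratic, long cells can be treated directly.

\begin{proposition}\label{prop:spectral}
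Let $H>3/4$ and $h(x)=xx^\top$. For all $\kappa,\delta>0$ there exists
$d_2(H,\kappa,\delta)$ such that, if $d\ge d_2$, every cell with
$|I|^{4H-3}\ge d/\lambda^2$ has an estimator satisfying
$\P(\err(\hat F)>\kappa\sqrt d)\le\delta$.
\end{proposition}

\begin{proof}
For $t\in I$, let $u(t):=\int_Ir(t-s)\,ds$, which is of order $|I|^{2H-1}$.
Consider the positive trace-class operator on $L^2(I)$ with kernel
$r(t-s)/\sqrt{u(t)u(s)}$. It is conjugate to the Markov kernel $r(t-s)/u(t)$,
which is at least $c/|I|$. By Doeblin's argument, its top eigenvalue $\mu_1=1$
is simple, with eigenfunction $\sqrt u$, and the others satisfy
$1-c\ge\mu_2\ge\mu_3\ge\cdots$. Since $H>3/4$,
\[
 \sum_k\mu_k^2\le C|I|^{2-4H}\iint_{I\times I}r(t-s)^2\,ds\,dt\le C .
\]
The Karhunen--Lo\`eve expansion of $Z/\sqrt u$ provides independent standard
Gaussian vectors $g_k\in\R^d$ such that
\[
 \int_Iu^{-1}ZZ^\top dt=\sum_k\mu_kg_kg_k^\top,\qquad
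 g_1=G_I/\sqrt{\gamma(I,I)} .
\]
Let $\mathsf S$ be the symmetric part of the observable matrix
$\lambda^{-1}\int_Iu^{-1}dY-(\sum_k\mu_k)\Id$. Then
\[
 \mathsf S=g_1g_1^\top+\mathsf R,\qquad
 \mathsf R=-\Id+\sum_{k\ge2}\mu_k(g_kg_k^\top-\Id)+\Xi .
\]
The term $\Xi$ comes from $W$, and satisfies
$\E\|\Xi\|_{\HS}^2\le Cd^2\lambda^{-2}|I|^{3-4H}\le Cd$.

The following estimates hold with probability tending to one as $d\to\infty$,
uniformly in $I$ and $\lambda$. Fix $m\ge2$. The vectors $g_k/\sqrt d$ with
$k\le m$ are asymptotically orthonormal, so that
$\|\sum_{k=2}^m\mu_kg_kg_k^\top\|\le(1-c)d+o(d)$. For $k>m$ we have
$\mu_k\le Cm^{-1/2}$. Applying (G3) on a $1/4$-net of the unit sphere, of size
at most $9^d$, gives
\[
 \Big\|\sum_{k>m}\mu_k(g_kg_k^\top-\Id)\Big\|\le C(\sqrt d+dm^{-1/2}).
\]
For $m$ large, the top eigenvalue of $\mathsf R$ is therefore at most
$(1-c/2)d$. By interlacing, so is the second eigenvalue of $\mathsf S$.

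The unit vector $\hat g=g_1/|g_1|$ is uniform and independent of $\mathsf R$.
Hence $\E|\mathsf R\hat g|^2=d^{-1}\E\|\mathsf R\|^2_{\HS}\le Cd$. It follows
that $\mathsf S\hat g=d\hat g+o(d)$. Thus a top unit eigenvector $v$ of
$\mathsf S$ is within $o(1)$ of $\pm\hat g$, and we take
$\hat F=\sqrt{d\gamma(I,I)}\,v$.
\end{proof}

\section{Synchronisation of the local signs}

We now compare two signal paths which explain the same observations. Where the
estimators are accurate, their block averages agree up to a sign. The purpose
of this section is to show that this sign is the same at arbitrarily distant
times.

Fix $N\ge\max\{N_0,2D+2\}$, depending only on $H$, and large enough for
\eqref{eq:scales} below. Call two cells \emph{neighbours} if one is a child of
the other, or if they have the same level and their indices differ by at most
$4$. A cell is a neighbour of itself. By \eqref{eq:gamma}, there is
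$\gamma_0>0$ such that $\gamma(I,J)\ge\gamma_0$ for all neighbours. Fix
$\kappa\in(0,1]$ with $C_0\kappa<\gamma_0$. From now on, \emph{typical} means
$\kappa$-typical.

A \emph{realisation} consists of a signal path and the increments of an
observation path. Given an estimator for $I$, we call $I$ \emph{accurate} if
the error is at most $\kappa\sqrt d$ and $(I,I)$ is typical. This is a property
of the realisation on $I$. For two realisations, with block averages $G$ and
$G'$, we say that $I$ \emph{has sign} $\sigma\in\{\pm1\}$ if
$|G_I-\sigma G'_I|\le2\kappa\sqrt d$.

\begin{lemma}\label{lem:sign}
Let $I$ and $J$ be neighbours, typical in both realisations. If they have signs
$\sigma$ and $\sigma'$, then $\sigma=\sigma'$. If the realisations have the same
observation increments, a cell which is accurate in both has exactly one sign,
denoted by $\sigma_I$.
\end{lemma}

\begin{proof}
By \eqref{eq:typ}, both $\langle\sigma G'_I,\sigma'G'_J\rangle$ and
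$\langle G'_I,G'_J\rangle$ are positive. This proves the first assertion. For
the second, the estimator takes the same value in both realisations, so a sign
exists by the triangle inequality. Uniqueness is the case $I=J$ of the first
assertion.
\end{proof}

\begin{proposition}\label{prop:sync}
There exist $\delta>0$ and $d_3$, depending only on $H$ and $\kappa$, with the
following property. Let $d\ge d_3$, and suppose that every cell of level at
least $k_0$ has an estimator with $\P(\err>\kappa\sqrt d)\le\delta$. Let
$p\ge3$, and let $U$ be a union of $n\ge2p$ consecutive cells of level $k_0$.

Then there is a Borel set $\mathcal E$ of realisations on $U$, with
$\P(\mathcal E^c)\le C/p$, such that the following holds. For any two
realisations in $\mathcal E$ with the same observation increments, there are
cells $I$ among the first $p$ and $J$ among the last $p$ which are accurate in
both and satisfy $\sigma_I=\sigma_J$.
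\end{proposition}

\begin{proof}
We call the cells of level $k_0$ \emph{bottom cells}, and number those in $U$
from $1$ to $n$. A cell of level $k_0+j$ is said to have \emph{height} $j$.

\emph{Step 1: strong cells.} A bottom cell is \emph{strong} if it is accurate.
A higher cell is strong if it is accurate, forms a typical pair with each of its
children, and has more than $N/2$ strong children. Otherwise the cell is
\emph{weak}. The event that $I$ is weak belongs to $\sigma(\cH(I))$. Let $w_j$
be the supremum of its probability over cells of height $j$, and put $w_{-1}=0$.
Among $N/2$ or more weak children, two have indices differing by at least $D$.
By \eqref{eq:two},
\[
 w_j\le\delta+6(N+1)e^{-c\kappa^2d}+N^2w_{j-1}^{4/3}.
\]
If $N^2(3\delta)^{4/3}\le\delta$ and $d$ is large, then $w_j\le3\delta$ for all
$j$.

\emph{Step 2: open heights.} Fix a bottom cell $s$ with
$\ell(s):=\min\{s,n+1-s\}\ge p$. The \emph{row} of height $j$ at $s$ consists of
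five consecutive cells of height $j$, the middle one containing $s$. Denote its
extreme cells by $A_j^-$ and $A_j^+$. Let $m$ be the number of $j\ge0$ with
$3N^j\le\ell(s)$. The rows of height $j<m$ lie in $U$, and $3N^m>\ell(s)$. Say
that $j$ is \emph{open} at $s$ if $A^-_j$ and $A_j^+$ are strong and all pairs in
the row are typical. We claim that
\begin{equation}\label{eq:open}
 \P\big(\text{at most half of the heights }j<m\text{ are open at }s\big)
 \le3N^{-2m}\le27\,\ell(s)^{-2}.
\end{equation}
On this event, one of the three requirements fails for a set $S$ of at least
$m/6$ heights.

For $j<j'$, the distance between $A_j^+$ and $A^+_{j'}$ is at least
$|A_{j'}^+|-3|A_j^+|\ge|A^+_{j'}|/2$. By Lemma~\ref{lem:decor}, if $N$ was chosen
large enough,
\begin{equation}\label{eq:scales}
 \sum_{j'\ne j}\cor\big(\cH(A_j^+),\cH(A_{j'}^+)\big)
 \le C\sum_{i\ge1}N^{-i(1-H)}\le1 .
\end{equation}
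We may thus apply (G1) with exponent $2$. The probability that $A_j^+$ is weak
for at least $m/6$ heights is at most $2^m(3\delta)^{m/12}$. This is at most
$N^{-2m}$ for $\delta$ small. The same holds for $A^-_j$.

Suppose instead that each row with height $j\in S$ contains an atypical pair.
For each such $j$ there are cells $J_j,J'_j$ in the row, possibly equal, and a
sign $\varsigma_j$, such that
\[
 \sum_{j\in S}\varsigma_j\big(\langle G_{J_j},G_{J'_j}\rangle
 -d\gamma(J_j,J'_j)\big)>\kappa d|S| .
\]
There are at most $31^m$ choices for $S$, the cells and the signs. For each
choice, the left-hand side is a centred quadratic form. Its matrix has norm at
most $1$ and squared Hilbert--Schmidt norm at most $d|S|$. By \eqref{eq:gamma}
and Schur's test, the covariance of the family of all $G_J$, with $J$ in one of
the rows, has norm at most $C$. So (G3) bounds the total probability by
$2\cdot31^me^{-c\kappa^2dm}$. This is at most $N^{-2m}$ for $d$ large, which
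proves \eqref{eq:open}.

Let $\mathcal E$ be the event that, for every $s$ with $\ell(s)\ge p$, more than
half of the corresponding heights are open at $s$. Summing \eqref{eq:open} gives
$\P(\mathcal E^c)\le C/p$.

\emph{Step 3: arcs.} Take two realisations in $\mathcal E$ with the same
observation increments. Two majorities intersect, so a cell of positive height
which is strong in both has a child which is strong in both. Iterating, we
obtain a nested chain of such cells which ends at a bottom cell. We call this
chain a \emph{leg}, and its last cell the \emph{foot}. By Lemma~\ref{lem:sign},
the sign is constant along a leg.

Likewise, for each $s$ with $\ell(s)\ge p$, some height $j$ is open at $s$ in
both realisations. Legs from $A_j^-$ and $A_j^+$ then form an \emph{arc} of
height $j$, with feet $u<s<v$. The pair $(A^-_j,A^+_j)$ is typical, so all the
cells of the arc have the same sign.

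Consider two arcs, of heights $j$ and $j'$, whose feet satisfy
$u\le u'\le v\le v'$. We claim that they have the same sign. If $j\le j'$, the
leg with foot $u'$ contains a cell $J$ of height $j$. Since $u\le u'\le v$, this
cell belongs to the row of the first arc. It is accurate in both realisations,
and in both it forms a typical pair with an extreme cell of that row.
Lemma~\ref{lem:sign} gives the claim. If $j>j'$, we use the leg with foot
$v\in[u',v']$ in the same way.

The intervals $[u,v]$ spanned by the arcs cover the real interval $[p,n+1-p]$.
In a minimal subcover, consecutive intervals satisfy $u<u'\le v<v'$. All the
corresponding arcs therefore have the same sign. We take for $I$ the left foot
of the first arc, and for $J$ the right foot of the last.
\end{proof}

\section{Instability of the filter}

It remains to connect the synchronised sign with the initial condition and with
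the current value of the signal. Fix $t$, and let $X'$ be a copy of
$X|_{[0,t]}$, conditionally independent given $\cY_t$. Then $(X',Y)$ has the same
law as $(X,Y)$ on $[0,t]$. In particular $W':=Y-\lambda\int h(X')$ is a Brownian
motion, and
\begin{equation}\label{eq:replica}
 \lambda\int_0^s\big(h(X_u)-h(X'_u)\big)\,du=W'_s-W_s,\qquad s\le t .
\end{equation}
Block averages are now computed from $X$ and $X'$. The conclusion of
Proposition~\ref{prop:sync} is a statement about pairs of paths, so it applies
to $(X,Y)$ and $(X',Y)$. The observation increments are generated from the
signal in the same way as in the stationary model. Thus, on $[T,\infty)$,
probabilities differ from the stationary ones by at most the bound in
Lemma~\ref{lem:TV}.

\subsection{Strong observations}

Put $q_s:=\langle\varphi(X_s),\varphi(X'_s)\rangle$. On windows of bounded
length, strong observations determine the path up to one sign.

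\begin{lemma}\label{lem:local}
Let $H>1/2$ and $d\ge2$, and assume Condition~\ref{cond:sign}. Let the signal be
either $X$, with $\mu(\{0\})=0$, or the stationary process $Z$. Fix $\ell\ge1$
and $\eps>0$. As $\lambda\to\infty$, the probability that there is a sign
$\sigma$ with
\[
 \sup_{s\in U}\big(|X_s-\sigma X'_s|+|q_s-\sigma|\big)<\eps
\]
tends to one, uniformly in $t$ and in intervals $U\subset[0,t]$ with
$1/\ell\le|U|\le\ell$.
\end{lemma}

\begin{proof}
Almost surely, neither $X$ nor $Z$ visits the origin. Indeed, their paths are
locally H\"older of some order $\alpha>1/2$, and their marginal densities are
bounded on compact subsets of $(0,\infty)$. On such a set, and for a bounded
H\"older norm, a grid of mesh $1/n$ bounds the probability of a visit by
$O(n^{1-\alpha d})$.

Suppose that the assertion fails along a sequence $\lambda_n\to\infty$, $t_n$,
$U_n$. We may assume that the lengths $|U_n|$ converge, and that the left
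endpoints converge in $[0,\infty]$. Rescale each $U_n$ to $[0,1]$. Both marginals
of $(X,X')$ then converge in law to a rescaled piece of $X$ or of $Z$. Along a
subsequence, the pair converges in law to some $(z,z')$. By \eqref{eq:replica},
$h(z_s)=h(z'_s)$ for all $s$, so that $z_s=\pm z'_s$. The paths are continuous
and avoid the origin, so the sign does not depend on $s$. The event in the
statement contains a neighbourhood of every such pair. By the portmanteau
theorem its probability tends to one, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unstable}]
Take $N$, $\kappa$ and $\delta$ as in Section~6, and set
\[
 d_0(H):=\max\{2,\ d_1,\ d_3,\ \eta_0^2/(\kappa^2\delta)\}.
\]

Apply Lemma~\ref{lem:local} to $Z$, with $t=1$ and $U=[0,1]$. For the cell
$I=(0,1]$, it shows that $\min_\pm|\pm G'_I-G_I|\to0$ in probability, and hence
in $L^2$, as $\lambda\to\infty$. We can realise $G'_I$ as a Borel function of
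$Y|_{[0,1]}$ and an independent uniform variable. Freezing the latter at a
suitable value gives $\epsilon_0<\eta_0$ for all large $\lambda$. By
Proposition~\ref{prop:renorm}, $\epsilon_k<\eta_0$ for every $k$. By Chebyshev's
inequality, Proposition~\ref{prop:sync} applies with $k_0=0$.

Let $0<\eps<\kappa$. Choose an integer $T\ge1$ for which the bound in
Lemma~\ref{lem:TV} is at most $\eps$. Choose $p$ such that the bound $C/p$ in
Proposition~\ref{prop:sync} is at most $\eps$. Neither choice depends on
$\lambda$.

Suppose first that $t\ge T+2p$, and take $U=(T,\lfloor t\rfloor]$. With
probability at least $1-4\eps$, both $(X,Y)$ and $(X',Y)$ belong to
$\mathcal E$. There are then cells
\[
 I\subset[0,T+p],\qquad J\subset[\lfloor t\rfloor-p,t],
\]
accurate in both realisations, with $\sigma_I=\sigma_J$. For $\lambda$ large,
uniformly in $t$, Lemma~\ref{lem:local} provides signs $\sigma$ and $\sigma'$ on
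these two windows with probability at least $1-\eps$. By the uniqueness in
Lemma~\ref{lem:sign}, $\sigma=\sigma_I$ and $\sigma'=\sigma_J$. Hence
$\sigma=\sigma'$, and $|q_t-q_0|\le2\eps$ with probability at least $1-5\eps$.

For $1/\ell\le t\le T+2p$, the same conclusion follows from
Lemma~\ref{lem:local} with $U=[0,t]$. For $t<1/\ell$, we have
$\E|q_t-q_0|\le2\E|\varphi(X_t)-\varphi(X_0)|\le\eps$ if $\ell$ is large. We have
shown that
\[
 \lim_{\lambda\to\infty}\ \sup_{t\ge0}\ \E|q_t-q_0|=0 .
\]
By conditional independence, $\E q_t=\E^\mu|\pi_t^\mu(\varphi)|^2$, while
$\E q_0=\E^\mu|\E^\mu[\varphi(X_0)\mid\cY_t]|^2\ge|\mu(\varphi)|^2$. The theorem
follows.
\end{proof}

\begin{remark}
The same proof applies to the stationary signal, and shows that
\[
 \lim_{\lambda\to\infty}\ \inf_{t\ge1}\
 \E\big\|\E[\varphi(Z_0)\varphi(Z_t)^\top\mid\cY_t]\big\|_{\HS}^2
 =\lim_{\lambda\to\infty}\ \inf_{t\ge1}\ \E[q_0q_t]=1 .
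\]
The conditional law thus has long-range order, although $Z$ is mixing.
\end{remark}

\subsection{Weak observations}

When $\lambda$ is small, Lemma~\ref{lem:local} is not available. We use instead a
large initial condition, which reveals the sign on a long initial cell.

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
The parameters are chosen in the following order. First take $\kappa$ and $\eps$
small, depending only on $H$, and then $p$ with $C/p\le\eps$. Next take $d$
large, so that Proposition~\ref{prop:spectral} holds with failure probability
$\min\{\delta,\eps/p\}$, so that $d\ge d_3$, and so that each pair of cells is
$\kappa/2$-typical with probability at least $1-\eps/p$. Given $\lambda$, we then
take $L=N^{k_0}$ large and choose $x$ with $|x|=e^{2L}$.

Let $t=nL$ with $n\ge2p+3$. Put $I_0=(0,L]$, $I_3=(3L,4L]$ and $J=(t-L,t]$. The
bound of Lemma~\ref{lem:TV} for $T=3L$ tends to zero as $L\to\infty$. Apply
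Proposition~\ref{prop:sync} to $U=(3L,t]$. With probability at least $1-C\eps$,
both realisations belong to $\mathcal E$, the first $p$ and the last $p$ bottom
cells are accurate in both, and consecutive cells among these form typical
pairs in both. By Lemma~\ref{lem:sign}, on this event $\sigma_{I_3}=\sigma_J$.

We next identify $\sigma_{I_3}$. Write $X_s=e^{-s}x+\bar X_s$ and
$X'_s=e^{-s}x+\bar X'_s$, and let $y:=\int_0^L(\bar X_s-\bar X'_s)\,ds$.
Integrating $e^s$ against \eqref{eq:replica} gives
\[
 xy^\top+yx^\top=\lambda^{-1}\int_0^Le^s\,d(W'-W)_s
 -\int_0^Le^s\big(\bar X_s\bar X_s^\top-\bar X'_s\bar X_s'^\top\big)\,ds .
\]
The left-hand side has Hilbert--Schmidt norm at least $|x||y|$. That of the
right-hand side has mean at most $C_{d,\lambda}e^L$. Hence
$\E|y|\le C_{d,\lambda}e^{-L}$.

Compute the averages over $I_0$ from $\bar X$ and $\bar X'$, and those over
$I_3$ from $X$ and $X'$. For large $L$, the cell $I_0$ then has sign $+1$ with
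probability at least $1-\eps$. Moreover, since $\bar X_s=Z_s-e^{-s}Z_0$, the two
averages of the first realisation differ from those of $Z$ by terms which tend
to zero in probability as $L\to\infty$. The pair $(I_0,I_3)$ is therefore typical
in both realisations with probability at least $1-C\eps$. By
Lemma~\ref{lem:sign}, we conclude that $\sigma_J=\sigma_{I_3}=+1$ with
probability at least $1-C\eps$, uniformly in $n$.

Now fix $L$ and let $n$ be large. Put $\hat G:=\E[G_J\mid\cY_t]$. By Jensen's and
H\"older's inequalities,
\[
 \|G_J-\hat G\|_2\le\|G_J-G'_J\|_2\le C(\kappa+\eps^{1/4})\sqrt d .
\]
Let $J^+=(t,t+L]$. As $n\to\infty$, the quantity $\E\langle G_{J^+},G_J\rangle$
converges to its stationary value, which is at least $\gamma_0d$. If $\kappa$ and
$\eps$ were chosen small enough, then for large $n$
\[
 \tfrac12\gamma_0d\le\E\langle G_{J^+},\hat G\rangle
 \le C\sqrt d\,L^{-H}\int_t^{t+L}\big\|\E[X_s\mid\cY_t]\big\|_2\,ds .
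\]
Let $m_s:=\E[X_s\mid\cY_s]$ be the mean of $\pi^x_s$. For $s\ge t$ we have
$\|\E[X_s\mid\cY_t]\|_2\le\|m_s\|_2$. Hence $\limsup_s\|m_s\|_2>0$.

Finally, $\pi_s^{-x}$ is the reflection of $\pi^x_s$, and has mean $-m_s$. The
Cauchy--Schwarz inequality gives
\[
 |m_s|^2\le\pi^x_s(|\cdot|^2)\,\|\pi^x_s-\pi^{-x}_s\|_{\TV}.
\]
Since $\sup_s\E|X_s|^4<\infty$, the expectation of
$\|\pi^x_s-\pi^{-x}_s\|_{\TV}$ cannot tend to zero.
\end{proof}

\appendix
\section{Estimates for the fractional Ornstein--Uhlenbeck process}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:decor}]
The increments of $W$ on disjoint intervals are independent, and so are $W$ and
the different coordinates of $Z$. By the Cauchy--Schwarz inequality and density,
it suffices to consider $\xi=\int Z^1df$ and $\xi'=\int Z^1df'$, where $f$ and
$f'$ are finitely supported signed measures on $I$ and $J$.

For $\psi\in C^2(\bar I)$, put $\|\psi\|_I:=\max_{j\le2}|I|^j\sup_I|\psi^{(j)}|$.
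We claim that
\begin{equation}\label{eq:sob}
 \Big|\int\psi\,df\Big|\le C|I|^{1-H}\|\psi\|_I\|\xi\|_2 .
\end{equation}
Extend $\psi$ to a function $\Psi(\cdot/|I|)$ on $\R$, where $\Psi$ has Sobolev
norm $\|\Psi\|_{W^{2,2}}\le C\|\psi\|_I$. By Parseval's identity and the
Cauchy--Schwarz inequality against the spectral density,
\[
 \Big|\int\psi\,df\Big|^2\le C\|\xi\|_2^2\,|I|^{2-2H}
 \int|\hat\Psi(u)|^2|u|^{2H-1}\big(1+u^2/|I|^2\big)\,du .
\]
The last integral is at most $C\|\Psi\|^2_{W^{2,2}}$, which proves
\eqref{eq:sob}. Taking $\psi=1$ gives (i).

Split $|\cdot|^{2H-2}$ into an integrable function supported in $[-1/2,1/2]$ and
a smooth function whose $j$-th derivative is $O((1+|t|)^{2H-2-j})$. The
convolution of the first part with $e^{-|\cdot|}$ is a multiple of $e^{-|t|}$ for
$|t|\ge1$. It follows that $|r^{(j)}(t)|\le C|t|^{2H-2-j}$ for $|t|\ge1$ and
$j\le4$.

We have $\E\xi\xi'=\int\psi\,df$ with $\psi(s)=\int r(t-s)\,f'(dt)$. Applying
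\eqref{eq:sob} on $J$ gives
\[
 \sup_I|\psi^{(j)}|\le C|J|^{1-H}\Delta^{2H-2-j}\|\xi'\|_2,\qquad j\le2 .
\]
Applying \eqref{eq:sob} on $I$ now gives the first bound in (ii). For $s_0\in I$,
the norm $\|\psi-\psi(s_0)\|_I$ satisfies the same bound as $\|\psi\|_I$, with an
additional factor $|I|/\Delta$. So does the difference
$\E\xi\xi'-f(I)\psi(s_0)$, compared with $\E\xi\xi'$. By (i), this estimate
extends to all $\xi\in\cH(I)$, and the subtracted term vanishes when
$\Lambda_I\xi=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:TV}]
Choose a smooth function $g$ which vanishes on $(-\infty,T-1]$, equals $e^{-t}$
on $[T,\infty)$, and satisfies $\|g\|_{W^{2,2}}\le Ce^{-T}$. The formula for the
spectral density shows that the Cameron--Martin norm of a coordinate of $Z$ is
dominated by the $W^{2,2}$ norm. Condition on $(X_0,Z_0)$. Since $g(0)=0$, the
shift $g\,(X_0-Z_0)$ belongs to the Cameron--Martin space of the conditioned
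process, with the same norm. The total variation distance between a Gaussian
measure and its shift is at most the norm of the shift. Since
$X=Z+g\,(X_0-Z_0)$ on $[T,\infty)$, integration over $(X_0,Z_0)$ gives the
result.
\end{proof}

\end{document}
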